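\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\Lang{{\rm Lang}}

\title{Complementing Unambiguous Finite Automata over the Binary Alphabet
Requires $2^{n^{1-o(1)}}$ States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complement of a language given by an $n$-state unambiguous finite
automaton (UFA) has a UFA of quasipolynomial size when the alphabet is unary.
For larger alphabets, the published lower bounds are quasipolynomial, while the
best upper bound is $\sqrt{n+1}\cdot 2^{n/2}$. This paper shows that the upper
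bound is optimal up to a factor $n^{o(1)}$ in the exponent.

(1) For every large $n$ there is an $n$-state UFA over the binary alphabet such
that every nondeterministic automaton for the complement has at least
$2^{n/2^{O(\sqrt{\log n})}}$ states. This many states are needed even to accept
one particular rejected word while avoiding the language of the UFA.

(2) Over every alphabet with at least two letters, complement, difference and
symmetric difference of UFAs therefore have state complexity $2^{n^{1-o(1)}}$.
This holds whether or not the resulting automaton has to be unambiguous.

The proof is an explicit recursive construction and does not use communication
complexity.
\end{abstract}

\section{Introduction}

A nondeterministic finite automaton (NFA) is called unambiguous, or a UFA, if no
word has two accepting runs. A deterministic automaton can be complemented
without adding states, whereas an $n$-state NFA may need $2^n$ states
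\cite{Bi93}. This paper determines where UFAs lie between these extremes.

Colcombet \cite{Co15} conjectured that polynomially many states suffice.
Raskin \cite{Ra18} disproved this with a unary family for which the complement
needs $n^{(\log\log\log n)^{\Omega(1)}}$ states. Czerwi\'nski, D\k{e}bski,
Gogasz, Hoi, Jain, Skrzypczak, Stephan and Tan \cite{CDG23}, improving on a
thesis of D\k{e}bski, showed that a weaker form of the conjecture is true for the
unary alphabet: the complement has a UFA with $n^{\log n+O(1)}$ states. They
also pointed to the wide gap which remains for larger alphabets.

For such alphabets, Jir\'asek, Jir\'askov\'a and \v{S}ebej \cite{JJS18} gave the
upper bound $2^{0.79n+\log n}$, and Indzhev and Kiefer \cite{IK22} lowered it to
$\sqrt{n+1}\cdot 2^{n/2}$. G\"o\"os, Kiefer and Yuan \cite{GKY22} proved the
lower bound $n^{\log n/(\log\log n)^{O(1)}}$ for the binary alphabet and posed
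the problem of closing the gap. Their method cuts the input into two parts and
applies a lower bound from communication complexity. The underlying
communication bound has since been made optimal by Pabbaraju \cite{Pa26}.
However, by the protocol of Yannakakis \cite{Ya91}, no argument which counts
rectangles at a single cut can give more than $n^{O(\log n)}$. The same method
has been applied to the negation of other unambiguous devices
\cite{Vi24,CRTV26}. An exponential lower bound for complementing two-way NFAs
has also been announced \cite{OA26}; it concerns a different model and is not
used here.

The present work shows that the complement of an $n$-state binary UFA can
require
\[
2^{\,n/2^{O(\sqrt{\log n})}} \;=\; 2^{n^{1-o(1)}}
\]
states, even for an NFA. So there is no complementation procedure with
$2^{n^{1-\varepsilon}}$ states for any $\varepsilon>0$, and the quasipolynomial
bound of \cite{CDG23} fails almost as badly as possible once there is a second
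letter. Table~\ref{table} compares the bounds.

\begin{table}[t]
\caption{State complexity of complementing an $n$-state UFA. The lower bounds
hold for NFAs and the upper bounds are attained by UFAs.}
\label{table}
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Alphabet & Lower Bound & Source & Upper Bound & Source\\
\hline
Unary & $n^{(\log\log\log n)^{\Omega(1)}}$ & \cite{Ra18} &
 $n^{\log n+O(1)}$ & \cite{CDG23}\\
Two or more letters & $n^{\log n/(\log\log n)^{O(1)}}$ & \cite{GKY22} &
 $\sqrt{n+1}\cdot 2^{n/2}$ & \cite{IK22}\\
Two or more letters & $2^{n/2^{O(\sqrt{\log n})}}$ & Theorem~\ref{th:main} &
 $\sqrt{n+1}\cdot 2^{n/2}$ & \cite{IK22}\\
\hline
\end{tabular}
\end{center}
\end{table}

The idea of the proof is as follows. While reading a rejected word, an NFA for
the complement implicitly maintains a set of states of the UFA. This set contains
all reachable states and finally avoids the accepting ones. The aim is a word
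for which every such sequence passes through many different sets. These numbers
are easy to multiply if ambiguity is allowed: interrupt one hard word after every
letter and run a second hard word, many times, on a second automaton. To restore
unambiguity, any two runs have to meet in a competition which at most one of
them survives. But the complementing NFA can learn from the competition that a
run has died, so the competition itself must be as hard as the bound to be
proved. This circularity is broken by measuring the hardness for the two
competitors separately and by recursion on the sum of the two parameters. The
result is a construction which multiplies the exponent by $r/2$ and the number of
states by roughly $O(r)$. Iterating it with growing $r$ gives the theorem.

The description of a UFA by a graph on its states follows Indzhev and Kiefer
\cite{IK22}. Proposition~\ref{prop:sets} is the usual argument for complements
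of NFAs, and the bundles below are in the spirit of von Neumann's redundant
wires \cite{vN56}. Apart from the upper bounds quoted in Corollary~\ref{co:ops},
the paper is self-contained. Logarithms are to base $2$, and all constants hidden
in $O(\cdot)$ are absolute.

\section{Technical Concepts and Methods}

This section introduces three tools.
\begin{itemize}
\item Words are treated as sequences of relations on a graph, and NFAs for the
complement are replaced by certificates.
\item Bundles allow two runs to be merged in a way that a small certificate
cannot exploit.
\item Pauses make the sizes of certificates multiply.
\end{itemize}

\subsection{Finite Automata}

An NFA has a finite set of states, sets of starting and accepting states, and
transitions labelled by letters. $\Lang(A)$ denotes the set of words on which the
NFA $A$ has a run from a starting state to an accepting state.

\begin{propo}\label{prop:sets}
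Let $A$ and $B$ be NFAs with disjoint languages, and let $B$ have $N$ states and
accept $a_1\ldots a_m$. Then there are sets $X_0,\ldots,X_m$ of states of $A$, at
most $N$ of them different, such that $X_0$ contains the starting states, $X_i$
contains every $a_i$-successor of a state in $X_{i-1}$, and $X_m$ contains no
accepting state.
\end{propo}

\begin{proof}
Fix an accepting run $q_0,\ldots,q_m$ of $B$ on the word. Let $X_i$ be the set of
states which $A$ can reach on some word on which $B$ can reach $q_i$. This set
depends only on $q_i$. The first two properties are immediate, and the third
holds because the languages are disjoint.
\end{proof}

\subsection{Steps and Certificates}

Graphs are finite and simple, and $p\sim q$ means that $p$ and $q$ are adjacent.
Intuitively, vertices are states, and an edge allows two states to be reached by
the same word. A \emph{step} from a graph $G$ to a graph $G'$ is a relation $R$
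between their vertices with the following property:
\begin{quote}
if $(p,p')$ and $(q,q')$ are different members of $R$, and $p=q$ or $p\sim q$,
then $p'\sim q'$.
\end{quote}
For example, each of the following is a step: deleting vertices; adding new
vertices without predecessors; replacing a vertex by a clique of vertices with its
neighbours; identifying two non-adjacent vertices. A vertex \emph{waits} if the
step relates it just to itself. A step on a part $U$ of a graph can be extended by
letting the rest wait, provided that it only relates vertices which have the same
neighbours outside $U$.

A \emph{process} is a sequence of steps $R_1,\ldots,R_m$, where $R_i$ leads from
$G_{i-1}$ to $G_i$. If all $G_i$ equal $G$, it is a \emph{word on $G$}. A
\emph{path} is a sequence $p_0,\ldots,p_m$ with $(p_{i-1},p_i)\in R_i$. Two paths
which start at the same vertex are adjacent from the moment at which they first
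differ, so they cannot end at the same vertex. Thus a graph with one starting
vertex, one accepting vertex and steps as letters is a UFA.

A \emph{certificate} for a process is a sequence of sets $X_0,\ldots,X_m$ such
that $p\in X_{i-1}$ and $(p,q)\in R_i$ imply $q\in X_i$. The vertices in $X_i$ are
\emph{marked} at time $i$, and $X_i\cap U$ is the \emph{trace} on $U$ at that
time. The \emph{size} of a certificate for a word is the number of different
sets $X_i$. If every $G_i$ is embedded as an induced subgraph of one graph $G$,
then the process becomes a word on $G$, and each certificate for this word
restricts to a certificate for the process.

In a \emph{coloured} graph every vertex has colour $1$ or $2$, and steps between
coloured graphs are required to preserve colours.

\begin{definition}
An \emph{$(n,N)$-gadget} consists of a coloured graph with at most $n$ vertices,
vertices $s_i,t_i$ of colour $i$ with $s_1\sim s_2$ and $t_1\not\sim t_2$, and a
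word on the graph such that, for $i=1,2$,
\begin{enumerate}
\item there is no path from $s_i$ to $t_i$, and
\item every certificate with $s_i$ marked at the start and $t_i$ unmarked at the
end has size at least $N$.
\end{enumerate}
\end{definition}

\noindent
The traces on one colour form a certificate by themselves. So a certificate as in
item~2 has at least $N$ different traces on colour $i$. By
Proposition~\ref{prop:sets}, an $(n,N)$-gadget gives an $n$-state UFA, over a
large alphabet, whose complement needs $N$ states. The second colour is there to
make the recursion possible.

\subsection{Bundles}

Fix an integer $k\geq1$ and let $K=2k$. A \emph{bundle} is a clique of $K$
vertices. It is \emph{heavy} if at least $k$ of its vertices are marked, and
\emph{light} otherwise. In the processes below, the vertices of a bundle have the
same colour and are treated alike. Two bundles are called adjacent if all edges
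between them are present, and non-adjacent if none is.

To \emph{expand} a vertex is to replace it by a bundle with its neighbours. To
\emph{copy} a vertex is to replace it by two adjacent vertices with its
neighbours; a bundle is copied vertex by vertex. The expansion of a marked vertex
is heavy, and so is the copy of a heavy bundle.

\begin{lemma}\label{le:merge}
Let two adjacent bundles have the same neighbours among the other vertices.
There is a process, called \emph{merging}, which replaces them by one bundle while
the other vertices wait, and which has the following property. If one of the two
bundles is heavy at the start and fewer than $2^k$ traces occur on their union,
then the new bundle is heavy.
\end{lemma}

\begin{proof}
Every permutation of the $2K$ vertices is a step. Take a sequence of cyclic
shifts and swaps of the first two vertices whose partial products run through all
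permutations. Repeat it $2K+1$ times, and then delete the second bundle.

The number of marked vertices among the $2K$ never decreases, so it has a constant
value $j\geq k$ during one repetition. During this repetition the trace is moved
exactly by the permutations, so all $\binom{2K}{j}$ sets of size $j$ occur. As
$\binom{2K}{j}\geq\binom{2K}{k}\geq2^k$ for $k\leq j\leq 2K-k$, it follows that
$j>2K-k$. Hence more than $K-k=k$ vertices of the first bundle are marked at the
end.
\end{proof}

\subsection{Pauses}

A word $R_1,\ldots,R_m$ on a vertex set $U$ can be run inside a larger process
with a \emph{pause} before its first step, between any two steps and after its
last step.

\begin{lemma}\label{le:pause}
Suppose that every pause contains at least $|U|+1$ consecutive subprocesses,
called \emph{attempts}, during which $U$ waits. Consider a certificate in which no
vertex of $U$ loses its mark over the part of a pause before or after these
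attempts. Then one can choose an attempt in each pause during which the trace on
$U$ is constant. These traces $Y_0,\ldots,Y_m$ form a certificate for the word.
Furthermore, $Y_0$ contains the trace at the start and $Y_m$ is contained in the
trace at the end.
\end{lemma}

\begin{proof}
During the attempts of one pause, the trace can only grow, and it does so at most
$|U|$ times. So it is constant during one of them. The chosen trace contains the
trace at the start of its pause and is contained in the trace at the end of its
pause. All claims follow.
\end{proof}

\noindent
The lemma is used as follows. If the $Y_i$ take at least $a$ values and every
attempt shows at least $b$ traces on a set $U'$ disjoint from $U$, then at least
$ab$ pairs of traces occur on $U$ and $U'$.

\section{Separating and Compressing Bundles}\label{sec:scheme}

This section gives a general scheme for building gadgets and a first application
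of it. Fix a real $\gamma\geq2$ and an integer $r\geq1$ with $\gamma^r=2^k$.

\subsection{Separators}

\begin{definition}
A \emph{separator of depth $d$} is a coloured graph $H$ with adjacent bundles
$A_1,A_2$ and non-adjacent bundles $B_1,B_2$, where the index is the colour,
together with a word $w_{x,y}$ on $H$ for all $x,y\in\{0,\ldots,r\}$ with $x+y=d$.
Every certificate for $w_{x,y}$ has to satisfy the following.
\begin{enumerate}
\item If $A_1$ is heavy at the start and $B_1$ is light at the end, its size is at
least $\gamma^x$.
\item If $A_2$ is heavy at the start and $B_2$ is light at the end, its size is at
least $\gamma^y$.
\end{enumerate}
\end{definition}

\noindent
A process can \emph{call} $w_{x,y}$ on two adjacent bundles of colours $1$ and
$2$. The bundles are moved onto $A_1$ and $A_2$, and each colour class of $H$
inherits the other neighbours of the corresponding bundle. Then $w_{x,y}$ is run
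while everything else waits. Finally only $B_1$ and $B_2$ are kept, and they take
the names of the two bundles. The only effect on the graph is that the two bundles
have become non-adjacent. The call \emph{loses} a bundle if the bundle is heavy
before the call and light after it.

The separator of depth $d$ is built from processes which call a separator $H$ of
depth $d-1$, one call at a time. A \emph{context} is a coloured graph which is
either disjoint from $H$, or contains $H$ as an induced subgraph in such a way that
vertices of $H$ with equal colour have the same neighbours outside $H$. Suppose
that every graph of a process is embedded in one of boundedly many contexts, all
calls using the same $H$. Form the union of these contexts, disjoint apart from
$H$ and without further edges. Then the process becomes a word on this union. The
vertices outside $H$ are its \emph{frame}.

\begin{definition}
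Let $x,y\in\{1,\ldots,r\}$ with $x+y=d$. A \emph{phase} is such a word which
starts with bundles $P_1,P_2$ of colour $1$ and $Q_1,Q_2$ of colour $2$. The pairs
$P_1P_2$, $Q_1Q_2$, $P_1Q_1$ and $P_2Q_2$ are adjacent. The \emph{cross pairs}
$P_1Q_2$ and $P_2Q_1$ are either both adjacent or both non-adjacent. The phase
ends with four bundles having the same names and adjacencies, except that $P_1Q_1$
and $P_2Q_2$ are now non-adjacent. Every certificate has to satisfy the following.
\begin{enumerate}
\item[(P1)] If $P_1$ and $P_2$ are both heavy at the start and both light at the
end, its size is at least $\gamma^x$.
\item[(P2)] If some $Q_i$ is heavy at the start and light at the end, its size is
at least $\gamma^y$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:separator}
Suppose that for $1\leq d\leq 2r$ and every separator of depth $d-1$, phases exist
for all $x,y$ as above and both kinds of cross pairs, in a common frame with at
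most $h$ vertices. Then there is a separator of depth $2r$ with $O(r(h+K))$
vertices.
\end{lemma}

\begin{proof}
If $y=0$, let $w_{x,y}$ move $A_1$ onto $B_1$ and delete everything else. The
first requirement is vacuous and the second is trivial. The case $x=0$ is
symmetric. This also gives a separator of depth $0$ with $4K$ vertices.

Given a separator of depth $d-1$, add the frame, the frame obtained by exchanging
the roles of the colours, and $O(K)$ vertices for the new inputs, outputs and
merges. For $x,y\geq1$ the word $w_{x,y}$ does the following.
\begin{enumerate}
\item Copy $A_1$ to get $P_1,P_2$, and copy $A_2$ to get $Q_1,Q_2$.
\item Run a phase which separates $P_1Q_1$ and $P_2Q_2$.
\item Run a phase, with the roles of the colours and of $x,y$ exchanged, which
separates $P_1Q_2$ and $P_2Q_1$.
\item Merge $P_1,P_2$ into $B_1$, and merge $Q_1,Q_2$ into $B_2$.
\end{enumerate}
Let $A_1$ be heavy and let the certificate have size below $\gamma^x\leq2^k$. By
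(P1), one $P_i$ is heavy after the first phase. By (P2) it is still heavy after
the second, so $B_1$ is heavy by Lemma~\ref{le:merge}. Now let $A_2$ be heavy and
the size be below $\gamma^y$. By (P2), both $Q_i$ are heavy after the first phase.
By (P1) one of them is heavy after the second, so $B_2$ is heavy. Each depth adds
$O(h+K)$ vertices.
\end{proof}

\subsection{Funnels}

A separator returns bundles, while a gadget has to return single vertices. A
\emph{funnel of strength $M$} is a graph with an input bundle, an output vertex
and a word which has no path from the input to the output. Every certificate with
the input heavy at the start and the output unmarked at the end must have size at
least $M$.

\begin{propo}\label{prop:assemble}
Given a separator $H$ of depth $2r$ with $h$ vertices and a funnel $F$ of strength
$\gamma$ with $f$ vertices, there is an $(O(h+rf),\gamma^r)$-gadget.
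\end{propo}

\begin{proof}
Intuitively, the separator provides as many pairwise non-adjacent copies of a
bundle as are wanted, and these are sent through $r$ funnels which interrupt each
other.

Let $D$ be the disjoint union of a copy of $H$, whose colours are now ignored,
copies $F_1,\ldots,F_r$ of $F$, and a vertex $t$. Define words $e_0,\ldots,e_r$ on
$D$. The word $e_0$ is empty, and $e_j$ does the following; vertices which are not
mentioned wait.
\begin{enumerate}
\item Copy $B_1$ onto $A_1$ and $A_2$, deleting the rest of $H$. Run $w_{r,r}$.
\item Move $B_2$ onto the input of $F_j$, deleting the rest of $F_j$ and all of
$H$ except $B_1$.
\item Run the word of $F_j$, with $f+1$ runs of $e_{j-1}$ as the attempts of each
pause.
\item Identify the output of $F_j$ with $t$, deleting the rest of $F_j$.
\end{enumerate}
Consider a certificate of size below $\gamma^r$ in which $B_1$ is heavy at the
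start of $e_j$ and $t$ is unmarked at its end. It is claimed that $B_1$ is heavy at
the end and that at least $\gamma^j$ traces occur on $F_1\cup\cdots\cup F_j$.

This is clear for $j=0$. Let $j\geq1$. Both $B_1$ and $B_2$ are heavy after item~1,
so the input of $F_j$ is heavy. The vertex $t$ is never marked, so the output of
$F_j$ is unmarked after item~3. By induction, every run of $e_{j-1}$ keeps $B_1$
heavy and shows $\gamma^{j-1}$ traces on $F_1\cup\cdots\cup F_{j-1}$. Now
Lemma~\ref{le:pause} proves the claim.

The graph of the gadget is the disjoint union of $H$ and two copies $D_1,D_2$ of
$D$, where all of $D_i$ has colour $i$. Let $s_i$ be a vertex of $A_i$ and let
$t_i$ be the vertex $t$ of $D_i$. The word expands $s_i$ to $A_i$ and runs
$w_{r,r}$. It then moves each $B_i$ onto the bundle $B_1$ of $D_i$, deleting
everything else, and runs $e_r$ first on $D_1$ and then on $D_2$.

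A path from $s_i$ to $t_i$ would have to pass from the input of some $F_j$ to its
output, so there is none. Suppose that a certificate of size below $\gamma^r$ marks
$s_i$ at the start but not $t_i$ at the end. Then a heavy bundle enters $D_i$, and
the claim gives $\gamma^r$ traces, a contradiction.
\end{proof}

\subsection{A First Gadget}

\begin{propo}\label{prop:first}
For every $k\geq1$ there is an $(O(k^2),2^k)$-gadget.
\end{propo}

\begin{proof}
Let $\gamma=2$ and $r=k$. For a funnel of strength $2$, take one bundle as the
input and one of its vertices as the output. The word is a cyclic shift followed
by the empty relation. A certificate of size $1$ with a heavy input is invariant
under the shift, so it marks the output.

For a phase, call $w_{x-1,y}$ on $P_1,Q_1$ and then on $P_2,Q_2$. Property (P2) is
immediate. Both calls are embedded in one context, which consists of $H$, a bundle
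$P$ of colour $1$ and bundles $Q',Q''$ of colour $2$. Each of these bundles is
adjacent to its own colour in $H$. It is adjacent to the other colour in $H$ if and
only if the cross pairs are adjacent. Furthermore, $P$ is adjacent to $Q'$ but not
to $Q''$. During the first call, $P_2$ and $Q_2$ wait on $P$ and $Q'$. During the
second call, $P_1$ and $Q_1$ wait on $P$ and $Q''$.

Under the assumption of (P1), each call loses its bundle of colour $1$ and so shows
$2^{x-1}$ traces on $H$. The bundle $P$ is heavy throughout the first call and light
throughout the second. Hence the size is at least $2^x$.

The frame has $O(K)$ vertices. Now apply Lemma~\ref{le:separator} and
Proposition~\ref{prop:assemble}.
\end{proof}

\section{Multiplying the Sizes of Certificates}\label{sec:multiply}

The phase just described spends $\Theta(K)$ vertices to gain a factor $2$. The next
theorem uses a known gadget inside each phase and gains a factor which is
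polynomially related to the $N$ of that gadget.

\begin{theorem}\label{th:amplify}
There is a constant $c_0$ with the following property. If there is an
$(n,N)$-gadget, where $N\geq(c_0n)^2$ is a power of $2$, then for every even
$r\geq2$ there is an $(O(r(n+r\log N)),N^{r/2})$-gadget.
\end{theorem}

\begin{proof}
Let $G$ be the graph of the given gadget. Put $\gamma=\sqrt N$ and
$k=(r/2)\log N$, so that $K=r\log N$. By Lemma~\ref{le:separator} and
Proposition~\ref{prop:assemble}, it suffices to give a funnel of strength $N$ and a
frame for the phases, each with $O(n+K)$ vertices.

\medskip\noindent\textbf{The funnel.}
Let $F$ consist of an input bundle $A$ and a copy of $G$, with all edges between
them. The output is $t_1$. The word repeats the following $K$ times. Shift $A$
cyclically. Copy the first vertex of $A$ to $s_2$ and move $t_1$ to $s_1$, deleting
the rest of $G$. Run the word of $G$. Identify $t_2$ with $t_1$, again deleting the
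rest of $G$.

A path from $A$ to the output would have to pass from $s_2$ to $t_2$ in one run, so
there is none. If $A$ is heavy, then $s_2$ is marked at the start of some run. If
the output is finally unmarked, then $t_2$ is unmarked at the end of this run, or
some later run starts with $s_1$ marked and ends with $t_1$ unmarked. So the
strength is $N$.

\medskip\noindent\textbf{The phase.}
Intuitively, $P_1$ and $Q_1$ are separated by running the word of $G$. This word is
interrupted by attempts of two kinds, which cost colour $1$ a factor
$\gamma^{x-1}$ and colour $2$ a factor $\gamma^{y-1}$. Attempts of the two kinds
never use $H$ at the same time, so one copy of $H$ serves both.

Each vertex will belong to the \emph{family} of one of the four given bundles and
have its colour. For the pairs $P_1P_2$, $Q_1Q_2$, $P_1Q_2$ and $P_2Q_1$, the two
families are always adjacent or always non-adjacent, just as the given bundles are.
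At the start, add two new bundles $P^*$ and $Q^*$, called the \emph{collectors}. The
bundle $P^*$ belongs to the family of $P_2$ and is adjacent to $P_2$ but not to
$Q_2$. The bundle $Q^*$ belongs to the family of $Q_1$ and is adjacent to $Q_1$ but
not to $P_1$. Three subroutines are used.

\begin{description}
\item[$P$-attempt.] Copy $P_2$. Call $w_{x-1,y}$ on the copy and $Q_2$. Merge the
copy with $P^*$.
\item[Compressing a bundle of the family of $P_1$.] Move the bundle onto the input
of a copy of $F$, all of whose vertices inherit the neighbours and the colour of the
bundle. Run the word of $F$ with $|F|+1$ $P$-attempts in each pause. Keep only the
output.
\item[$Q$-attempt.] This is done while the copy of $G$ in item~2 below is present.
Copy $Q_1$ and call the copy $Q$. Treat each vertex $v$ of colour $1$ of $G$ in turn:
expand $v$ to a bundle, call $w_{x,y-1}$ on this bundle and $Q$, compress the bundle,
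and put the resulting vertex back in the place of $v$. Finally merge $Q$ with $Q^*$.
\end{description}

\noindent
The phase itself first compresses $P_1$ to a vertex $p$. It then repeats the
following $K$ times.
\begin{enumerate}
\item Shift $Q_1$ cyclically and make a copy $q$ of its first vertex.
\item Move $p$ and $q$ onto $s_1$ and $s_2$ in a copy of $G$, whose two colour classes
inherit the other neighbours of $p$ and of $q$. Run the word of $G$. Each pause
consists of $n+1$ $Q$-attempts followed by $n+1$ $P$-attempts.
\item Keep only $t_1$ and $t_2$ from $G$. Let $t_1$ be the new $p$. Expand $t_2$ and
merge the result with $Q^*$.
\end{enumerate}
At the end, $p$ is expanded to the new $P_1$. The bundles $P_2$ and $Q_1$ are
deleted, and $P^*$ and $Q^*$ take their names.

All merges are allowed. The bundle merged with $P^*$ has just been separated from
$Q_2$. Treating $v$ changes the graph only by removing the edges between $v$ and $Q$.
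So at the end of a $Q$-attempt, $Q$ is non-adjacent to the whole family of $P_1$, as
$Q^*$ is. The same holds for the expansion of $t_2$, because $t_1\not\sim t_2$.

\medskip\noindent\textbf{The frame.}
At each time the graph consists of boundedly many blocks: bundles, single vertices,
and at most one copy each of $G$, $F$ and $H$. The adjacency of two vertices in
different blocks depends only on their blocks and colours, with one exception.
During a $Q$-attempt, it may also depend on two bits of a vertex $u$ of the block
$G$. The bit $\alpha$ is $1$ if a vertex $v$ is being treated and $u\sim v$; it
determines whether $u$ is adjacent to the block which replaces $v$. The bit $\beta$
is $1$ if $u$ has already been treated in this attempt; it determines whether a
vertex $u$ of colour $1$ is adjacent to $Q$. Outside $Q$-attempts both bits are $0$.

So replace the block $G$ by $G\times\{0,1\}^2$, where two triples $(u,\alpha,\beta)$
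and $(u',\alpha',\beta')$ are adjacent if and only if $u\sim u'$. Then every graph of
the phase is embedded in one of boundedly many contexts. These do not depend on $x$
and $y$, and each has $O(n+K)$ vertices outside $H$. The context stays fixed during
the permutations of a merge, so Lemma~\ref{le:merge} applies to all certificates of
size below $2^k$.

The embedding of the block $G$ is determined by the context and the vertex treated
most recently. Hence there is a constant $c_0$ such that each of the blocks $G$ and
$F$ is embedded in at most $c_0n$ ways. A set of the certificate and an embedding
determine the trace on the block. Since $N/(c_0n)\geq\gamma$, this gives:
\begin{quote}
$(*)$\quad Let $U$ be the block $F$ or one colour class of the block $G$. If at least
$N\gamma^{z-1}$ pairs of traces occur on $U$ and $H$, then the certificate has size
at least $\gamma^z$.
\end{quote}

\noindent\textbf{Proof of (P2).}
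Assume that the certificate has size below $\gamma^y$. The bundle $Q_2$ only waits
and passes through calls of $w_{x-1,y}$, none of which can lose it. This settles
$Q_2$.

Now suppose that $Q_1$ is heavy at the start and $Q^*$ is light at the end. Then
$Q_1$ is always heavy, and by Lemma~\ref{le:merge} every bundle merged with $Q^*$ is
light. So in every $Q$-attempt the bundle $Q$ starts heavy and ends light. One of the
calls of $w_{x,y-1}$ in the attempt loses it and thus shows $\gamma^{y-1}$ traces on
$H$.

Some vertex of $Q_1$ is marked from the start, so one of the $K$ runs of the word of
$G$ starts with $s_2$ marked. This run ends with $t_2$ unmarked, since the expansion of
$t_2$ is merged with $Q^*$. The colour class $2$ of $G$ waits throughout each pause.
Apply Lemma~\ref{le:pause} to this class and the $Q$-attempts. This gives
$N\gamma^{y-1}$ pairs of traces, and $(*)$ contradicts the assumption on the size.

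\medskip\noindent\textbf{Proof of (P1).}
Assume that the certificate has size below $\gamma^x$, that $P_1$ and $P_2$ are heavy
at the start, and that $P^*$ is light at the end. It has to be shown that the new
$P_1$ is heavy. The bundle $P_2$ is always heavy and every bundle merged with $P^*$ is
light. So every $P$-attempt shows $\gamma^{x-1}$ traces on $H$.

First, compressing a heavy bundle always yields a marked vertex. Otherwise
Lemma~\ref{le:pause}, applied to $F$ and the $P$-attempts, gives $N\gamma^{x-1}$ pairs
of traces, which is impossible by $(*)$.

Second, no vertex $v$ of colour $1$ of $G$ loses its mark over a $Q$-attempt. If $v$ is
marked, its expansion is heavy. The call of $w_{x,y-1}$ cannot lose this bundle, as the
size is below $\gamma^x$. By the first observation, the vertex put back is marked.

Third, a run of the word of $G$ which starts with $s_1$ marked ends with $t_1$ marked.
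Indeed, by the second observation Lemma~\ref{le:pause} applies to the colour class $1$
of $G$ and the $P$-attempts. If $t_1$ were unmarked, there would again be
$N\gamma^{x-1}$ pairs of traces.

By the first observation $p$ is marked initially, and by the third it remains marked.
Hence the new $P_1$ is heavy. This completes the proof.
\end{proof}

\noindent
The loss $c_0n$ in $(*)$ is the reason why the iteration is started from
Proposition~\ref{prop:first} rather than from a trivial gadget.

\begin{corollary}\label{co:iterate}
Let $k_0$ be a sufficiently large fixed power of $2$ and let $k_j=2^jk_{j-1}$ for
$j\geq1$. Then there are $(n_j,2^{k_j})$-gadgets with $n_j\leq 2^{O(j+1)}k_j$.
\end{corollary}

\begin{proof}
Start with Proposition~\ref{prop:first} for $k_0$. Obtain gadget $j$ from gadget $j-1$
by Theorem~\ref{th:amplify} with $r=2^{j+1}$. For an absolute constant $C\geq2$ one has
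$n_0\leq Ck_0^2$ and $n_j\leq C2^j(n_{j-1}+k_j)$, that is,
\[
n_j/k_j\leq C\,(n_{j-1}/k_{j-1}+2^j).
\]
By induction, $n_j\leq(2C)^{j+1}k_0k_j$. As $k_j\geq 2^jk_0\geq2^{j+1}$, this is at most
$k_j^{2+\log 2C}$. So if $k_0$ is large enough, the hypothesis
$2^{k_j}\geq(c_0n_j)^2$ of the theorem holds at every stage.
\end{proof}

\section{Reduction to the Binary Alphabet}\label{sec:binary}

Corollary~\ref{co:iterate} already gives the lower bound over growing alphabets. A
generic encoding of the letters would multiply the number of states by the number of
letters, which is too much. This section shows that each vertex can decode the part of
a letter which concerns it with little memory.

A \emph{program} of length $\ell$ and width $m$ is an automaton whose states are
arranged in layers $0,\ldots,\ell$ of at most $m$ states each, with transitions only
from one layer to the next. Its inputs have length $\ell$.

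\begin{definition}
A \emph{$(g,\ell,m)$-coding} of a gadget with vertex set $V$ consists of two programs
of length $\ell$ and width $m$ over $g$ symbols, both with first layer $V$.
\begin{enumerate}
\item The \emph{executor} has last layer $V$. On each input $a$ it has at most one path
between a given vertex of the first layer and a given vertex of the last. The pairs
connected in this way form a colour-preserving step $R_a$. Every step in the word of the
gadget is some $R_a$.
\item The \emph{probe} is deterministic. There are maps $\nu_1,\nu_2$ from the inputs
onto the vertices of colour $1$ and of colour $2$, respectively. When the probe is
started in $p$ on input $a$, its last state determines $p$ and, for $i=1,2$, whether
$\nu_i(a)$ is equal to $p$, adjacent to $p$ or neither.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:coding}
In Theorem~\ref{th:amplify}, let $K=r\log N$ be a power of $2$ and let the given gadget
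have a $(g,\ell,m)$-coding. Then the new gadget can be chosen to have a
$(\max(g,O(r^2)),\,2\ell+\log K+1,\,O(r(m+K)))$-coding.
\end{lemma}

\begin{proof}
The new graph is the union of $O(r)$ \emph{pieces}. A piece is a single vertex, a
bundle, or a copy of one colour class of $G$ with fixed bits. Two different pieces are
joined completely or not at all, unless they come from the same block $G$ or the same
copy of $G$ in a funnel. In that case the adjacency is that of $G$.

\medskip\noindent\textbf{The probe.}
An input consists of an old input $b$, a position in a bundle written in binary, and one
symbol which lists a piece of each colour. It names, in each listed piece, the single
vertex, the vertex at the given position, or the copy of the appropriate $\nu_i(b)$. A
vertex in a copy of $G$ runs the old probe on $b$. A vertex in a bundle compares the
position with its own, bit by bit. Together with the last symbol, this determines the
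answers. The width is $O(r(m+K))$.

\medskip\noindent\textbf{Making the steps uniform.}
Enlarging a step, so that it remains a step, can only remove certificates. The absence
of paths from $s_i$ to $t_i$ was due to the funnels $F_j$ of
Proposition~\ref{prop:assemble} alone. So the steps inside the separators may be
enlarged, and this is done as follows.

When a step acts in an inner separator, all vertices of the surrounding frames wait. This
is a step, since it preserves colours. During a $Q$-attempt, a vertex $(u,\alpha,\beta)$
waits whatever its bits are. This is a step as well, since the operations on the other
blocks preserve their adjacency to a vertex with any given bits. The bits change only on
the following three occasions.
\begin{itemize}
\item \emph{Taking out $v$.} The vertex $(v,0,0)$ moves to a single vertex $z$, which is
expanded afterwards. For $u\neq v$, the vertex $(u,0,\beta)$ moves to $(u,\alpha,\beta)$,
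where $\alpha=1$ if and only if $u\sim v$.
\item \emph{Putting back $v$.} The compressed vertex $z$ moves to $(v,0,1)$. For
$u\neq v$, the vertex $(u,\alpha,\beta)$ moves to $(u,0,\beta)$, provided that $\alpha$
correctly records whether $u\sim v$.
\item \emph{Before the merge with $Q^*$.} The vertices $(u,0,1)$ of the treated colour and
$(u,0,0)$ of the other colour move to $(u,0,0)$.
\end{itemize}
In each case the remaining vertices of the block are deleted. The first two relations are
steps for every vertex $v$ of the treated colour, and they contain the steps used in the
phase.

Recall that merges use only two permutations and that vertices of a bundle are selected
by a cyclic shift. Hence every step of the new word is now described by one of $O(r)$
\emph{instructions}, boundedly many for each frame and each $F_j$, together with at most
one parameter. An instruction is of one of three kinds:
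\begin{enumerate}
\item a fixed step;
\item a step of the old word, given as the parameter, on one specified copy of $G$, with a
fixed action on the other vertices;
\item taking out or putting back a vertex $v$, given as the parameter, in one specified
block $G$, with a fixed action on the vertices outside this block and $z$.
\end{enumerate}
An instruction of the second kind gives a step for every colour-preserving step on $G$, and
in particular for every $R_b$.

\medskip\noindent\textbf{The executor.}
An input consists of two old inputs $b,b'$ and an instruction. It denotes this instruction
with the parameter $R_b$ or $\nu_i(b')$, where $i$ is the treated colour. At the start, each
vertex guesses one of the following actions and remembers its guess and its piece.
\begin{itemize}
\item Do nothing.
\item If it lies in a copy of $G$, run the old executor on $b$.
\item If it lies in a copy of $G$, run the old probe on $b'$.
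\item If it is a single-vertex piece, guess a vertex $v$ of $G$ and run the old probe from
$v$ on $b'$.
\end{itemize}
The instruction prescribes one action for each piece, and all other guesses are discarded.
In the last case it also discards the guess unless the probe confirms $v=\nu_i(b')$. The
remaining states contain enough information to carry out the step, and there is at most one
path between any two vertices. Each piece needs $O(m+K)$ states per layer.

Finally, pad both programs to the same length and let each unused symbol act like some used
one.
\end{proof}

\begin{theorem}\label{th:main}
There is a constant $c$ such that, for every sufficiently large $n$, there are a UFA $U$
over $\{0,1\}$ with at most $n$ states and a word $w\notin\Lang(U)$ with the following
property. Every NFA which accepts $w$ and no word of $\Lang(U)$ has at least
\[
2^{\,n/2^{c\sqrt{\log n}}}
\]
states. In particular, this bound holds for every NFA recognising the complement of
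$\Lang(U)$.
\end{theorem}

\begin{proof}
The first gadget of Corollary~\ref{co:iterate} is a fixed finite object, so it has a coding
of length $1$. Apply Lemma~\ref{le:coding} at each stage $j\geq1$, where $r=2^{j+1}$ and
$K=2k_j$. Note that $\log k_j=j(j+1)/2+\log k_0$. So gadget $j$ has a
$(g_j,\ell_j,m_j)$-coding with $g_j,\ell_j\leq2^{O(j)}$. The width obeys the same
recurrence as $n_j$, so $m_j\leq2^{O(j)}k_j$.

Identify the last layer of the executor with its first layer. Take $s_1$ as the starting
state and $t_1$ as the accepting state. Two different accepting runs on one word would differ
at some visit to the first layer, since the paths of the executor are unique. They would then
be adjacent at all later visits and could not both end in $t_1$. So this automaton is a UFA.

Write the $i$-th symbol as $1^{i-1}0$ and give every state a counter for the ones. This yields
a binary UFA $U_j$ with at most $g_j\ell_jm_j\leq2^{aj}k_j$ states, for some constant $a$. Let
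$w$ be the binary code of the word of the gadget. It is rejected, as there is no path from $s_1$
to $t_1$.

Let an NFA with $M$ states accept $w$ and no word of $\Lang(U_j)$. Take the sets given by
Proposition~\ref{prop:sets} at the boundaries between the codes of the steps, and restrict them
to the first layer with counter $0$. They form a certificate of size at most $M$ with $s_1$
marked at the start and $t_1$ unmarked at the end. Hence $M\geq2^{k_j}$.

Given $n$, choose the largest $j$ with $2^{aj}k_j\leq n$. Then $j=O(\sqrt{\log n})$, and
$n<2^{a(j+1)}k_{j+1}=2^{(a+1)(j+1)}k_j$. Thus $k_j\geq n/2^{O(\sqrt{\log n})}$, and $U=U_j$ is
as required.
\end{proof}

\begin{corollary}\label{co:ops}
Fix an alphabet with at least two letters.
\begin{enumerate}
\item[(a)] For $n$-state UFAs, the worst-case number of states needed for the complement, the
difference and the symmetric difference is $2^{n^{1-o(1)}}$. This holds both for UFAs and for
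NFAs as the output.
\item[(b)] There are $n$-state weighted automata over the rationals which take only the values
$0$ and $1$, and for which every NFA accepting the words of value $1$ has at least
$2^{n^{1-o(1)}}$ states.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The lower bounds follow from Theorem~\ref{th:main}, taking the set of all words as the other
operand. The complement of an $n$-state UFA has a UFA with at most $\sqrt{n+1}\cdot2^{n/2}$
states \cite{IK22}. Products and disjoint unions preserve unambiguity, so the other two
operations need at most $2n$ times as many.

(b) Take $1$ minus the number of accepting runs of $U$. This needs one additional state.
\end{proof}

\noindent
The automata in part (b) are the image-binary automata of Kiefer and Widdershoven \cite{KW21}.

\section{Summary and Conclusion}

Over two letters, complementing an $n$-state UFA can require $2^{n/2^{O(\sqrt{\log n})}}$
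states, even if the result may be ambiguous. Together with the bound of Indzhev and Kiefer
\cite{IK22}, this determines the state complexity of complement, difference and symmetric
difference as $2^{n^{1-o(1)}}$. The quasipolynomial bound of \cite{CDG23} is therefore special
to the unary alphabet.

Three questions are left open.

(1) Is the complexity $2^{\Theta(n)}$? The factor $2^{O(\sqrt{\log n})}$ arises because each of
the $O(\sqrt{\log n})$ applications of Theorem~\ref{th:amplify} loses a constant factor in the
exponent.

(2) Does the union of two UFAs also require UFAs with $2^{n^{1-o(1)}}$ states? The present
method bounds the size of NFAs, for which union is cheap, so it does not apply directly.

(3) The word $w$ of Theorem~\ref{th:main} is very long. What is the complexity of
complementation for finite languages, or when only words of polynomial length matter?

\end{document}
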